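# The Color Threshold for Erdős–Gyárfás Balanced Colorings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(q,r)$ be the largest $n$ such that the edges of $K_n$ have a $q$-coloring in which every $r+1$ vertices see all $q$ colors. Affine planes give $N(q,r)\ge r^2$ when $r$ is a prime power and $q\le r+1$. Erdős and Gyárfás conjectured that $N(r,r)\le r^2$ for $r\ge3$, and Xia and Szeider recently settled $r=5$. We determine, up to a polylogarithmic factor, how many colors can be given up before the bound $r^2$ fails. For every large $r$, it holds with only $r-c_0\sqrt r$ colors, where $c_0>0$ is an absolute constant. For every large square prime power $r$, it fails with $r-\sqrt r\,(\log r)^{35}$ colors. The upper bound reduces to an exact statement about independent sets in one color class. The lower bound adds a vertex to the affine plane, using disjoint Baer subplanes and a random recoloring.

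## 1 Introduction

For integers $q,r\ge2$, a *$(q,r)$-coloring* of $K_n$ gives each edge one of $q$ colors so that all colors occur inside every set of $r+1$ vertices. In other words, each color class has independence number at most $r$. Let $N(q,r)$ be the largest $n$ admitting such a coloring. Merging two colors shows that $N(q,r)$ is nonincreasing in $q$. The number $N(q,r)+1$ is the set-coloring Ramsey number $R(r+1;q,q-1)$ of [6], and the $(r,r)$-colorings are the balanced colorings of the following conjecture [8].

> **Conjecture (Erdős–Gyárfás).** $N(r,r)\le r^2$ for all $r\ge3$.

The number $r^2$ comes from geometry. Color each pair of points of an affine plane of order $r$ by the direction of its line. Each color class then consists of $r$ disjoint cliques, so $N(q,r)\ge r^2$ for prime powers $r$ and $q\le r+1$. The conjecture was proved for $r=3$ in [5, 8] and for $r=4$ in [8]. Xia and Szeider [16] proved it for $r=5$ by a certified computation.

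The conjecture says that the affine plane cannot be beaten with $r$ colors. With two colors it is beaten easily, since $N(2,r)$ is exponential in $r$. We locate the point where this changes.

**Theorem 1.** *There are constants $c_0,C_0>0$ such that the following holds for all large $r$. If $r-c_0\sqrt r\le q\le r$, then $N(q,r)\le r^2$. Moreover, in every $(q,r)$-coloring of $K_{r^2}$, all but at most $C_0(r-q+1)^2$ color classes contain $r$ disjoint copies of $K_r$.*

**Theorem 2.** *If $r$ is the square of a sufficiently large prime power and $2\le q\le r-\sqrt r\,(\log r)^{35}$, then $N(q,r)\ge r^2+1$.*

**Corollary 1.** *For every large prime power $r$ and $r-c_0\sqrt r\le q\le r+1$,*
$$R(r+1;q,q-1)=r^2+1.$$
*For square prime powers $r$, the least $q$ for which this equality holds is $r-r^{1/2+o(1)}$.*

*Proof.* The affine coloring, Theorem 1 and monotonicity in $q$ give the first statement. Theorem 2 then gives the second. ∎

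The case $q=r$ of Theorem 1 is the conjecture for large $r$. We do not settle the finitely many remaining values of $r$.

**The reduction.** As in [16], we examine one sparse color class and use the other colors only to bound its local density. With $r-c_0\sqrt r$ colors, this class may exceed the Turán bound by an amount of order $r^{5/2}$, compared with $r^2$ in the conjecture. We show that it still leads to a graph whose subgraphs all have average degree at most $(1+\varepsilon)r$ (Section 3). A Main Lemma then excludes even one vertex too many (Section 4).

**The construction.** We join a new vertex, in each color, to the affine points of a Baer subplane. We then recolor some pairs at random. Afterwards, in each color, every independent set of $r+1$ vertices would have to follow a line across the subplane, and it would therefore contain a neighbor of the new vertex (Section 5).

**Contributions.** (i) *Exact values.* We determine $R(r+1;q,q-1)$ for large prime powers $r$ in a window of $\Theta(\sqrt r)$ values of $q$, and describe the extremal colorings. (ii) *Sharpness.* We construct colorings that beat the affine plane when the window is widened by a polylogarithmic factor. (iii) *An independence bound.* The Main Lemma has no error term and no maximum-degree hypothesis.

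## 2 Preliminaries

Logarithms are natural, and $r$ is always sufficiently large. For vertex sets of a graph, $e(Y)$ and $m(Y)$ count the edges and the nonedges inside $Y$, and $e(X,Y)$ counts the edges between disjoint sets. We write $\deg(v,Y)$ for the number of neighbors of $v$ in $Y$, and $\alpha$ for the independence number. For nonnegative vertex weights $x$, put
$$Q(x)=\sum_v x_v^2+2\sum_{uv\in E}x_ux_v,\qquad f(Y)=Q(\mathbf 1_Y)=2e(Y)+|Y|.$$

**Theorem 3 (Motzkin and Straus [13]).** *For all $x\ge0$, $Q(x)\ge(\sum_v x_v)^2/\alpha$. In particular, $f(Y)\ge|Y|^2/\alpha$.*

**Theorem 4 (Singer [15], Bruck [4]).** *Let $r=s^2$ with $s$ a prime power. The points of $PG(2,r)$ can be identified with $\mathbb Z_{r^2+r+1}$ so that the lines are the translates of a perfect difference set. The subgroup of order $r+s+1$ is then a subplane of order $s$, and every line meets each of its cosets in $1$ or $s+1$ points.*

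**Probability.** We use three standard bounds (see [9]).

- If $X$ is a sum of independent variables in $[0,K]$, with $\mathbb EX\le\mu$ and $0<t\le\mu$, then $\Pr[|X-\mathbb EX|\ge t]\le2e^{-t^2/(3K\mu)}$.
- If also $K=1$, then $\Pr[X\le\mathbb EX/2]\le e^{-\mathbb EX/8}$.
- (Janson) Let $E_i$ be the event that a set $S_i$ is contained in a random set whose elements are chosen independently. Suppose $\sum_{j:S_j\cap S_i\ne\emptyset}\Pr[E_j\mid E_i]\le\Delta$ for all $i$, including the term $j=i$. Then no $E_i$ occurs with probability at most $\exp(-\sum_i\Pr[E_i]/(2\Delta))$.

## 3 Reduction to One Color Class

We consider two properties of a graph. Both pass to induced subgraphs.

- **(L)** $Q(x)\le\beta(\sum_v x_v)^2+(1-\beta)\,r\sum_v x_v^2$ for all $x\ge0$.
- **(S)** $f(Y)\le(1+\varepsilon)r|Y|$ for every vertex set $Y$.

> **Main Lemma.** There is a constant $0<\varepsilon<1/100$ such that the following holds for all large $r$. Let $H$ have $n\le2r^2$ vertices and satisfy (S), and also (L) for some $0\le\beta\le r^{-1/2}$. If $r\alpha(H)\le n$, then $V(H)$ can be partitioned into cliques of size $r$.

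*Proof of Theorem 1 from the Main Lemma.* Put $c_0=\varepsilon/3$, $d=r-q+1$ and $\beta=d/r\le r^{-1/2}$. It suffices to consider a $(q,r)$-coloring on a set $V$ of $n\in\{r^2,r^2+1\}$ vertices.

The forms $Q$ of the $q$ color classes sum to $(\sum x_v)^2+(q-1)\sum x_v^2$. Apply Theorem 3 to all classes but one. Since $q-1=(1-\beta)r$, the remaining class satisfies (L).

For a color class, define
$$W(Y)=f(Y)-r|Y|=\sum_{v\in Y}\bigl(\deg(v,Y)-r+1\bigr).$$
Theorem 3 gives $W(V)\ge0$ in every color, and these numbers sum to $n(n-r^2+d(r-1))\le2dr^3$. Hence all but at most $4d^2/\varepsilon^2<q$ colors satisfy $W(V)\le\varepsilon^2r^3/(2d)$. Fix such a color class $G$. We show that $n=r^2$ and that $V$ splits into $r$-cliques of $G$.

Start with $Y=V$ and $k=r$. We maintain $\alpha(G[Y])\le k$ and $|Y|\in\{rk,rk+1\}$. While $G[Y]$ has minimum degree $b-1\le r-2$, perform the following round.

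1. Delete the closed neighborhood of a vertex of minimum degree, and decrease $k$ by one. This lowers $f$ by at least $b^2$, so $W$ grows by at most $r(r-b)$. Now $|Y|>rk$, and so $k\ge1$.
2. Delete vertices of maximum degree until $|Y|=rk+1$. By Theorem 3 each has degree at least $r$, so each deletion lowers $W$ by more than $r$.

Step 2 deletes $r-b$ vertices, or possibly $r-b-1$ in the first round. The final graph $H=G[Y]$ therefore has minimum degree at least $r-1$, and $W(Y)\le W(V)+r\le\varepsilon^2r^3/d$.

Suppose that $X\subseteq Y$ violates (S), that is, $W(X)>\varepsilon r|X|$. By (L), $W(X)\le\beta|X|^2$. Thus $|X|>\varepsilon r^2/d$ and $W(X)>\varepsilon^2r^3/d$. But the minimum degree of $H$ gives $W(X)\le W(Y)$, a contradiction.

So $H$ satisfies (S), and the Main Lemma partitions $Y$ into $r$-cliques. In particular $r$ divides $|Y|$. Hence no round was performed, and $n=r^2$. ∎

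## 4 The Independence Bound

This section proves the Main Lemma. We fix a small absolute constant $\gamma\le1/1000$, specified at the end of the proof. We then choose $\xi>0$ small in terms of $\gamma$, and put
$$\varepsilon=\xi^2/100,\qquad T=4\log(1/\varepsilon).$$
As $\xi\to0$, we have $T\to\infty$ and $\xi T^2\to0$. For a vertex set $B$, write
$$B^+=\max(|B|-r,0),\qquad B^-=\max(r-|B|,0),\qquad \sigma(B)=B^-+m(B)/r.$$

### 4.1 Two Estimates

The first estimate shows that few outside vertices have many neighbors in a near-clique of size about $r$.

**Lemma 1.** *Let $B\subseteq V(H)$.*

*(a) $B^+\le3m(B)/r$.*

*(b) Suppose $|B|\le2r$. Let $Z$ be disjoint from $B$, and let $10\sqrt r\le a_z\le\deg(z,B)$ for $z\in Z$. Then $\sum a_z^2\le4\sigma(B)\,(r^2+\sum a_z)$.*

*(c) If $|B|\le2r$ and $\sigma(B)\le r/80$, then at most $800\sigma(B)$ vertices outside $B$ have at least $r/10$ neighbors in $B$.*

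*Proof.* Let $b=|B|$. Applied to $\mathbf 1_B$, property (L) gives $2m(B)\ge(1-\beta)b(b-r)$. This proves (a).

For (b), first assume $\sum a_z\le2r^2$. Apply (L) with weight $1$ on $B$ and weight $y_z=a_z/(2r)$ on $Z$. Since $\sum y_z\le r$, we obtain
$$\sum_z y_z\bigl(2a_z-\beta(2b+r)-ry_z\bigr)\le2m(B)+(1-\beta)b(r-b)\le2r\sigma(B).$$
Each bracket on the left is at least $a_z$, so $\sum a_z^2\le4r^2\sigma(B)$. In general, split $Z$ into at most $1+\sum a_z/r^2$ groups, each with sum at most $2r^2$.

For (c), apply (b) to the vertices in question, with $a_z=\deg(z,B)$. It gives $\frac r{10}\sum a_z\le4r^2\sigma(B)+\frac r{20}\sum a_z$, and hence $\sum a_z\le80r\sigma(B)$. ∎

A random subset $I$ of a set $X$ is *$\pi$-spread* if $\Pr[S\subseteq I]\le\prod_{x\in S}\pi_x$ for all $S\subseteq X$, where $0\le\pi_x\le1$.

**Lemma 2.** *Fix $\theta>0$. Let $I\subseteq X$ be $\pi$-spread, with $|X|\le4r^2$. Let $a_x\ge0$ satisfy $\sum_x\pi_xa_x\le\mu r$, where $\mu\le\theta/8$. Then*
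$$\Pr\Bigl[\sum_{x\in I}a_x-\max_{x\in I}a_x\ge\theta r\Bigr]\le\frac{8\mu}{\theta^3}\sum_{x:\,a_x\ge20\sqrt r}\pi_x\frac{a_x^2}{r^2}+r^{-3}.$$

*Proof.* Suppose the event occurs and $x$ attains the maximum. Put $t=\lceil\theta r/(2a_x)\rceil$. After any $t-1$ elements are removed from $I\setminus\{x\}$, the remaining weights sum to at least $\theta r/2$. So the sum of $a_{y_1}\cdots a_{y_t}$ over ordered tuples of distinct elements of $I\setminus\{x\}$ is at least $(\theta r/2)^t$.

By Markov's inequality, this happens together with $x\in I$ with probability at most $\pi_x\zeta^t$, where $\zeta=2\mu/\theta\le1/4$. We have $\zeta^t\le\zeta/t^2\le8\mu a_x^2/(\theta^3r^2)$. The elements with $a_x<20\sqrt r$ contribute at most $4r^2\cdot4^{-\theta\sqrt r/40}\le r^{-3}$ in total. ∎

We will enlarge independent sets by the following *$\theta$-step* on a set $K$. If at least $\theta r$ vertices of $K$ have no neighbor in the current independent set, add one of them uniformly at random. Otherwise the step *fails*. Whatever the history, a given vertex is added with probability at most $1/(\theta r)$. So steps on disjoint new sets preserve spreadness, with $\pi_x=1/(\theta r)$ for the new vertices.

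### 4.2 Sets Without Near-Cliques

Call $C\subseteq Y$ *clean in $Y$* if $\bigl||C|-r\bigr|\le\xi r$, $m(C)\le\xi r^2$ and $e(C,Y\setminus C)\le\xi r^2$.

**Lemma 3.** *Suppose that no set is clean in $R\subseteq V(H)$. Then there is a $(T/r)$-spread random independent set $I_0\subseteq R$ such that*
$$\Gamma:=r\,\mathbb E|I_0|-|R|\ge\varepsilon|R|.$$
*Moreover, $R$ can be partitioned into a set $Z$ and clusters $C$ with*
$$|Z|+\sum_C\bigl(\sigma(C)+e(C,R\setminus C)/r\bigr)\le13\Gamma.$$

*Proof.* Give the vertices of $R$ independent exponential clocks of rate $1/r$. When the clock of a remaining vertex rings, put the vertex into $I_0$ and remove its current closed neighborhood as a cluster. Stop at time $T$, and let $Z$ be what remains. The set $I_0$ is independent. It is $(T/r)$-spread because its clocks all ring by time $T$.

Let $z(\tau)$ be the expected number of vertices remaining at time $\tau$. Let $b(C)$ count the edges from $C$ to the vertices remaining just after its removal. In any graph, summing $m(C)$ over all closed neighborhoods $C$ counts each induced three-vertex path once, and summing $b(C)$ counts it twice. All remaining clocks have the same rate, so
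$$\mathbb E\sum_C b(C)=2\,\mathbb E\sum_C m(C).\tag{1}$$
Put $g=\frac1r\,\mathbb E\sum_C\bigl((|C|-r)^2+2m(C)\bigr)$. Removing $C$ lowers $f$ by $|C|^2-2m(C)+2b(C)$. By (1) and (S), $\mathbb E\sum_C(|C|^2+2m(C))\le(1+\varepsilon)r|R|$. Expanding the square in $g$ gives
$$\Gamma\ge g-\varepsilon|R|-2z(T).\tag{2}$$

Since $(|C|-r)^2\ge r^2-2r|C|$, the quantity $g$ accumulates at a rate of at least $\max(0,z+2z')$. Multiply by $\varphi(\tau)=\min(1,e^{\tau/2-T/4})$ and integrate by parts, using $\varphi(0)=\varepsilon$:
$$g\ge\int_0^T\varphi\,(z+2z')\,d\tau\ge\int_{T/2}^Tz\,d\tau-2\varepsilon|R|\ge\tfrac T2\,z(T)-2\varepsilon|R|.$$
As $T\ge20$, we get $2z(T)\le g/5+\varepsilon|R|$. Then (2) gives $\Gamma\ge4g/5-2\varepsilon|R|$, and in particular $r\,\mathbb E|I_0|\ge|R|/2$.

No cluster is clean in $R$, so each satisfies $(|C|-r)^2+m(C)+e(C,R\setminus C)\ge\xi^2r^2$. Also $\sum_C e(C,R\setminus C)\le2\sum_C b(C)$. By (1), it follows that $\xi^2r^2\,\mathbb E|I_0|\le\frac52rg$. Hence $g\ge20\varepsilon|R|$. This yields $\Gamma\ge g/2\ge\varepsilon|R|$ and $z(T)\le g$.

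Finally, $\sum_C C^-=r|I_0|-|R|+|Z|+\sum_C C^+$, and this has expectation at most $\Gamma+\frac52g$ by Lemma 1(a). The terms $(m(C)+e(C,R\setminus C))/r$ have expected sum at most $\frac52g$. So the quantity in the statement has expectation at most $\Gamma+6g\le13\Gamma$, and some outcome gives the required partition. ∎

### 4.3 One Vertex from Each Block

Start with $Y=V(H)$. While some set $C$ is clean in $Y$, define a *block* and its *core* by
$$B=\{v\in Y:\deg(v,C)\ge|C|-\gamma r\},\qquad K=B\cap C,$$
and remove $B$ from $Y$. Counting nonedges in $C$ and edges leaving $C$ gives $|C\setminus B|\le3\xi r/\gamma$ and $|B\setminus C|\le2\xi r$. For small $\xi$, this has three consequences.

- **(B1)** $0.9r\le|K|\le|B|\le1.1r$ and $\sigma(B)\le r/200$. Each vertex of $B$ has at most $2\gamma r$ nonneighbors in $B$.
- **(B2)** Each vertex of $Y\setminus B$ has at least $\gamma r/2$ nonneighbors in $K$.
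- **(B3)** $e(K,Y\setminus B)\le5\xi r^2/\gamma$.

Let $B_1,\dots,B_p$ be the blocks in order of removal, so $p\le3r$. Let $R$ be the final remainder, and take $I_0$ and $\Gamma$ from Lemma 3.

In each $B_i$ choose a maximal family of disjoint nonadjacent pairs, and call these *couples*. Let $\nu$ be the total number of couples, and put $U=\sum_iB_i^-$. Every nonedge of a block meets a couple. So (B1) and Lemma 1(a) give
$$\sum_im(B_i)/r\le4\gamma\nu,\qquad\sum_iB_i^+\le12\gamma\nu.\tag{3}$$

Starting from $I_0$, perform $\theta$-steps on $K_p,\dots,K_1$ in this order, with $\theta=\gamma/4$. We may assume $T\ge1/\theta$, so the set stays $(T/r)$-spread.

Consider the step on $K_i$. For the vertices $x$ that remained after $B_i$ was removed, let $a_x=\deg(x,K_i)$. By (B2), any one such vertex leaves at least $2\theta r$ vertices of $K_i$ available. A failure therefore implies the event of Lemma 2. By (B3) we may take $\mu=5T\xi/\gamma$. By Lemma 1(b), the step fails with probability at most
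$$\frac{8\mu}{\theta^3}\cdot\frac T{r^3}\cdot8r^2\sigma(B_i)+r^{-3}\le\frac{\sigma(B_i)}{2r}+r^{-3},$$
provided $\xi$ is small enough. Taking the expected size of the final independent set, we get
$$r\alpha(H)\ge|R|+\Gamma+pr-\tfrac12\sum_i\sigma(B_i)-3/r.$$
On the other hand, $r\alpha(H)\le n=|R|+pr+\sum_iB_i^+-U$. With (3), this gives
$$\Gamma+U/2\le14\gamma\nu+3/r.\tag{4}$$

If $\nu=0$, then (4) and $\Gamma\ge\varepsilon|R|$ force $R=\emptyset$ and $U=0$. By (3), every block is then a clique of size exactly $r$, as required.

### 4.4 Two Vertices from Some Blocks

It remains to rule out $\nu\ge1$. In this subsection, the constants in $O(\cdot)$ do not depend on $\gamma$ or $\xi$. By (4), $\Gamma+U=O(\gamma\nu)$.

**More blocks.** Put $\eta=1/200$. Every cluster of Lemma 3 with $\sigma(C)\le\eta r$ and $e(C,R\setminus C)\le\eta r^2$ now also counts as a block, equal to its own core. There are $O(\Gamma/r)$ other clusters, and by Lemma 1(a) they contain $O(\Gamma)$ vertices. So the total number $P\le3r$ of blocks satisfies
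$$rP\ge n-O(\gamma\nu),\qquad\sum_B\sigma(B)=O(\gamma\nu).\tag{5}$$
All cores have between $0.9r$ and $1.1r$ vertices. Order the blocks with the new ones first, followed by $B_p,\dots,B_1$. Then each core has at most $\eta r^2$ edges to earlier cores.

**Choosing a density.** For a block $B$ with core $K$, let $x_Br^2$ be the number of edges between $K$ and the couples outside $B$. Suppose that $h$ blocks have $x_B\ge4$. Apply (S) to the union of their cores and all the couples. It shows that these values $x_B$ sum to at most $2h+3\nu/r$, and hence to at most $6\nu/r$.

Let $n_i$ be the number of blocks with $x_B>2^i$. Then $\sum_{i\ge2}2^in_i\le12\nu/r$, so some $i\in\{2,\dots,9601\}$ has $2^in_i\le\eta\nu/(4r)$. Put $\kappa=\eta2^{-i}$, which is bounded below by an absolute constant. Call $B$ *overloaded* if $x_B>\eta/\kappa$. At most $\kappa\nu/(4r)$ blocks are overloaded.

**Selecting couples.** Select each couple independently with probability $\kappa/r$. Discard a selected couple in either of two cases:

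- One of its vertices has at least $r/10$ neighbors in another block. By Lemma 1(c) and (5), only $O(\gamma\nu)$ couples are of this kind.
- An edge joins it to another selected couple. By (S) the couples span at most $2r\nu$ edges, so this discards at most $4\kappa^2\nu/r$ couples in expectation.

The retained couples form an independent set. Their expected number is at least $(\kappa\nu/2-O(\gamma\nu))/r$.

**Extending.** Go through the blocks in order. Skip those that are overloaded or contain a retained couple, and perform a $\frac14$-step on the core $K$ of every other block $B$.

To bound the failure probability at $B$, let $X$ consist of the following elements:

- the couples $\{y,z\}$ outside $B$, with $\pi=\kappa/r$ and $a=\deg(y,K)+\deg(z,K)$;
- the vertices $y$ of earlier cores, with $\pi=4/r$ and $a=\deg(y,K)$.

The retained couples outside $B$ and the vertices added so far form a $\pi$-spread subset of $X$, and $\sum\pi_xa_x\le5\eta r<r/32$.

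By Lemma 1(c), the probability that an added vertex has at least $r/10$ neighbors in $B$ is $O(\sigma(B)/r)$. If none does, all chosen elements have $a_x\le r/5$, and a failure implies the event of Lemma 2 with $\theta=1/4$.

A couple with $a_x\ge20\sqrt r$ has a vertex with at least $a_x/2$ neighbors in $K$. Also $x_B=O(1)$. Applying Lemma 1(b) separately to the two kinds of elements gives $\sum_{a_x\ge20\sqrt r}a_x^2=O(r^2\sigma(B))$. So the step fails with probability at most $O(\sigma(B)/r)+r^{-3}$.

A block containing $j\ge1$ retained couples contributes $2j\ge1+j$ vertices. Taking expectations and using (5), we obtain
$$r\alpha(H)\ge rP-\frac{\kappa\nu}4+\frac{\kappa\nu}2-O(\gamma\nu)\ge n+\Bigl(\frac\kappa4-O(\gamma)\Bigr)\nu.$$
We choose $\gamma$ so small that the last bracket is positive for all the possible values of $\kappa$. This contradicts $r\alpha(H)\le n$ and proves the Main Lemma. ∎

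## 5 The Construction

We now prove Theorem 2. The notation of Section 4 is no longer in use. Let $r=s^2$, and put
$$L=\lceil\log r\rceil,\qquad\delta=L^{34}/s,\qquad\rho=L^{-10},\qquad\eta=L^{-3}.$$
A *$c$-line* is a line of direction $c$.

### 5.1 The Geometry

**Lemma 4.** *The affine plane $AG(2,r)$ has $r-s$ directions $c$, called ordinary, and pairwise disjoint point sets $B_c$ with the following properties.*

*(i) $B_c$ meets every line whose direction is not $c$.*

*(ii) $B_c$ is covered by $s+1$ $c$-lines, called fixed lines.*

*(iii) Each point lies on at most $2(s+1)$ fixed lines in total.*

*Proof.* Use the model of Theorem 4. Let $B$ be the subgroup, and take a line $\ell$ as the line at infinity. There are $r-s+1$ cosets of $B$, and $\ell$ has $r+1$ points. So exactly $r-s$ cosets meet $\ell$ in a single point $c$. For these put $B_c=(c+B)\setminus\{c\}$. Every line meets $c+B$, which gives (i).

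The subplane $B$ is covered by $s+1$ lines $g_i+\ell$ through $0$. Their translates by $c$ are the fixed $c$-lines. If $x\in c+g_i+\ell$, then $x-g_i=c+c'$ for some $c'\in\ell$. Since $\ell$ is a perfect difference set, this has at most two solutions $c\in\ell$ for each $i$. This gives (iii). ∎

Declare each direction *spare* independently with probability $\delta$. A pair of points is spare if its direction is, and the two points are then *spare neighbors*. With high probability, both of the following hold.

- The number $d$ of spare directions satisfies $\delta r/2+1\le d\le2\delta r$.
- Any two points $x,x'$ off a line $\Lambda$ have at most $7\delta^2r$ common spare neighbors on $\Lambda$.

For the second statement, ignore the point of $\Lambda$ on the line $xx'$, if there is one. Every other $y\in\Lambda$ involves two distinct directions and shares a direction with at most two other points. So the indicators split into three independent families, each with mean sum at most $\delta^2r=L^{68}$, and Chernoff's bound applies.

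Fix such a choice. A point off $\Lambda$ has at least $d-1$ spare neighbors on $\Lambda$. Inclusion–exclusion over at most $1/(14\delta)$ points gives the following.

- **(E)** Any $j$ points off a line $\Lambda$ together have at least $\min(j\delta r/4,\ r/60)$ spare neighbors on $\Lambda$.

**Lemma 5.** *There is a family $\mathcal A$ of at most $\exp(15s/L^{22})$ point sets, each of size at most $(1+\rho)r$, with the following property. Every set $I$ with fewer than $20sL^2$ spare pairs satisfies $|I\setminus A|\le2\rho s$ for some $A\in\mathcal A$.*

*Proof.* Let $|A|\ge(1+\rho)r$. By the Cauchy–Schwarz inequality in each spare direction, the points of $A$ have on average at least $d(|A|/r-1)\ge\rho\delta|A|/4$ spare neighbors in $A$.

Delete from $I$ the at most $\rho s$ points with more than $40L^{12}$ spare neighbors in $I$. We now run the algorithm of Kleitman and Winston [11], starting with $A$ equal to the whole plane. While $|A|>(1+\rho)r$, remove a point with the most spare neighbors in $A$, breaking ties by a fixed order. If that point is in $I$, record it and also remove its spare neighbors.

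Each recorded point shrinks $A$ by a factor of at most $1-\rho\delta/4$. So at most $t=5s/L^{23}$ points are recorded, and at most $t(40L^{12}+1)\le\rho s$ points of $I$ are removed. The recorded set determines the final $A$, so there are at most $(r^2+1)^t\le e^{3Lt}$ possible outcomes. ∎

### 5.2 The Coloring

The vertices are the $r^2$ points and one new vertex $v$. The colors are the ordinary directions that are not spare, in a fixed order. Their number is at least $r-s-2\delta r\ge r-s(\log r)^{35}$.

Declare each line *open* independently with probability $1/s$. Let $R_c$ be the union of the open $c$-lines, and let $H_c$ be the union of $R_c$ and the fixed $c$-lines.

A pair of points is *free* if it is spare or lies on an open line. A color $c$ is *eligible* for a pair if the direction of the pair is not $c$, both points lie in $H_c$, and at least one lies in $R_c$. Give each pair an independent uniform label from $\{1,\dots,2L\}$, and color as follows.

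- A free pair with label $i\le L$ receives its $i$-th eligible color, if it has that many.
- Every other pair of points receives its direction, if that direction is a color.
- The edges from $v$ to $B_c$ receive color $c$.
- The remaining edges are colored arbitrarily.

For a given pair, different colors are eligible independently. By Lemma 4(iii), the expected number of eligible colors is at most $1+4(s+1)/s\le6$. Since $r^4\,6^L/L!=o(1)$, with high probability no pair has more than $L$ eligible colors.

Fix a color $c$. Call a pair *marked* if its label equals $\min(L,i+1)$, where $i$ is the number of its eligible colors that precede $c$. Pairs are marked with probability $1/(2L)$, independently of each other and of the open lines. When no pair has more than $L$ eligible colors, *every free marked pair for which $c$ is eligible has color $c$.*

### 5.3 Five Properties

For $A\in\mathcal A$, call a $c$-line *crowded* if it contains more than $4L$ points of $A$. Let $h(A)$ be the number of crowded lines. Fix $A'\subseteq A$ by deleting all but $4L$ points from each crowded line.

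**Lemma 6.** *With probability $1-o(1/r)$, the following hold for all $A\in\mathcal A$ and all lines $\Lambda$.*

**(P1)** *Any $4L$ points of a $c$-line contain a pair of color $c$.*

**(P2)** *Every set of at most $2s$ points with at least $20sL^2$ spare pairs contains a marked spare pair.*

**(P3)** *The number $k$ of open $c$-lines is within $\rho s$ of $s$. At most $h(A)/s+\rho s$ crowded lines are open. For $X=A'$ and $X=A'\setminus\Lambda$, we have $|X\cap R_c|\le|X|/s+\rho s$.*

**(P4)** *Suppose $\Lambda$ is not a $c$-line, and $J$ is a set of $j$ points off $\Lambda$ with $1\le j\le2\eta s$. Then more than $j$ points of $\Lambda\cap R_c$ form a marked spare pair with a point of $J$.*

**(P5)** *Suppose $|A'|\ge(1-4\rho)r$ and every line contains fewer than $(1-\eta)r$ points of $A'$. Then, after any $30L\rho s$ or fewer $c$-lines are deleted, $A'\cap R_c$ still contains a marked pair on an open line that is not a $c$-line.*

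*Proof.* A pair on a $c$-line with label above $L$ has color $c$. So (P1) fails with probability at most $r^{4L+1}2^{-\binom{4L}2}$. Property (P2) fails with probability at most $(r^2+1)^{2s}e^{-10sL}$.

Each quantity in (P3) is a sum of independent variables in $[0,4L]$ with mean at most $2s$. Each bound therefore fails with probability at most $2\exp(-s/(24L^{21}))$. This allows a union bound over $A$ and $\Lambda$.

For (P4), choose one spare pair to $J$ for each spare neighbor of $J$ on $\Lambda$. The neighbor lies in $R_c$ and its pair is marked with probability $1/(2Ls)$, independently for different neighbors. By (E), the expected number of successes is at least $100jL$. The failure probability is thus at most $e^{-12jL}$, while there are at most $2r^{2+2j}$ choices of $\Lambda$ and $J$.

For (P5), let $a=|A'|$, and call a line *rich* if it contains more than $L^2s$ points of $A'$. Any $N$ rich lines cover more than $NL^2s-\binom N2$ points, so there are at most $3s/L^2$ rich lines. Their intersections with $A'$ therefore have total size at most $a+5r/L^4$. Call a pair in $A'$ *good* if its line is neither rich nor a $c$-line. The number of good pairs is at least
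$$\tfrac12\bigl(a^2-(1-\eta)r(a+5r/L^4)-4La\bigr)\ge\eta r^2/4.$$

Keep each open $c$-line independently with probability $1/2$. A good pair *succeeds* if its two $c$-lines are open and kept, its own line is open, and it is marked. This has probability $1/(8Ls^3)$, so the expected number of successes is at least $s/(32L^4)$.

Each good pair involves three lines, and these determine it. Condition on the success of one good pair.

- At most $8La+L^4r/2$ good pairs share exactly one of its lines. Each succeeds with conditional probability at most $s^{-2}$.
- At most $16L^2+2L^2s$ good pairs share exactly two. Each succeeds with conditional probability at most $s^{-1}$.

So Janson's inequality applies with $\Delta=L^4$, and no pair succeeds with probability at most $\exp(-s/(64L^8))$.

If (P5) fails for $A$, then with conditional probability at least $2^{-30L\rho s}$ none of the deleted lines is kept, in which case no pair succeeds. Hence (P5) fails for $A$ with probability at most $2^{30s/L^9}\exp(-s/(64L^8))$. This allows a union bound over $\mathcal A$. ∎

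### 5.4 Verification

*Proof of Theorem 2.* Fix an outcome in which no pair has more than $L$ eligible colors and (P1)–(P5) hold for every color. Suppose that a set $I$ of $r+1$ vertices contains no edge of color $c$.

A $c$-line that is not open is a clique of color $c$, so it contains at most one point of $I$. Hence $|I\cap R_c|\ge k$. Choose $I_0\subseteq I\cap R_c$ of size $k$.

*The set $I_0$ is close to some $A'\cap R_c$.* By (P2), $I_0$ has fewer than $20sL^2$ spare pairs. Lemma 5 gives $A\in\mathcal A$ with $|I_0\cap A|\ge s-3\rho s$. By (P1) and (P3),
$$|I_0\cap A|\le|A'\cap R_c|\le|A'|/s+\rho s\le s+2\rho s.$$
So $|A'|\ge(1-4\rho)r$ and $h(A)\le|A|-|A'|\le5\rho r$. At most $6\rho s$ crowded lines are open, and thus $|I_0\cap A'|\ge s-3\rho s-24L\rho s$. It follows that both $I_0\setminus A'$ and $(A'\cap R_c)\setminus I_0$ have at most $30L\rho s$ points.

*The set $I_0$ is close to a line.* Delete the $c$-lines that meet $(A'\cap R_c)\setminus I_0$. What remains of $A'\cap R_c$ lies in $I_0$ and has no edge of color $c$. By (P5), some line $\Lambda$ must contain at least $(1-\eta)r$ points of $A'$. It is not a $c$-line, by the definition of $A'$. Now (P3) gives
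$$|I_0\setminus\Lambda|\le(\eta+2\rho)s+30L\rho s\le2\eta s.$$

*The set $I\cap H_c$ lies on $\Lambda$.* The set $\Lambda\cap R_c$ has $k$ points. Let $j\le2\eta s$ be the number of them missing from $I$. Since $|I\cap R_c|\ge k$, at least $j$ points of $I\cap H_c$ lie off $\Lambda$. If there is any such point, take $\max(j,1)$ of them as $J$. By (P4), more than $j$ points of $\Lambda\cap R_c$ are joined to $J$ in color $c$. All of these are missing from $I$, a contradiction.

So every $c$-line contains at most one point of $I$. As $|I|=r+1$, the set $I$ contains $v$ and one point of every $c$-line. In particular it contains all of $\Lambda\cap H_c$. By Lemma 4, one of these points lies in $B_c$, and its edge to $v$ has color $c$. This contradiction shows that every $r+1$ vertices see every color. Merging colors gives all smaller values of $q$. ∎

## 6 Discussion

**The method.** The quantity $\sqrt r$ enters the two bounds for different reasons. In Section 3, with $d=r-q+1$, a set violating (S) needs $W=\Omega(r^3/d)$, while an average color has $W=O(dr^3)$. These orders agree at $d=\sqrt r$. In Section 5, the subplane used by one color lies on about $\sqrt r$ parallel lines. About $\sqrt r$ spare directions, up to logarithmic factors, supply the edges needed between those lines.

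**Limitations.** The constants in Theorem 1 are far too weak to meet the range accessible to computation. We have not optimized the exponent $35$. Theorem 2 concerns square prime powers only.

**Related work.** Conlon, Fox, He, Mubayi, Suk and Verstraëte [6] showed that $N(q,r)$ is at least the largest size of an $r$-ary code of length $q$ and distance $q-1$. For prime powers $r$ and $2\le q\le r+1$, that size is $r^2$. Conlon, Fox, Pham and Zhao [7] proved an approximate converse near the zero-rate threshold for fixed alphabets, and suggested that equality might hold close to it. For our parameters that threshold is $q=r$. Theorems 1 and 2 show how far equality extends when the alphabet grows with the length. See [2, 12] for other results near this threshold.

Section 4 borrows two ideas. The decomposition into dense blocks, and the use of disjoint nonadjacent pairs inside them, come from Reed [14]. The random clustering in Lemma 3, analyzed through induced three-vertex paths, comes from Ailon, Charikar and Newman [1]. Kelly and Postle [10] proved a version of Reed's theorem for maximum average degree, which requires a polylogarithmic gap between the degree and the clique number. The Main Lemma instead uses (L) to obtain an exact bound in the presence of $r$-cliques.

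## 7 Conclusion

The bound $r^2$ of Erdős and Gyárfás holds for all large $r$ even after $c_0\sqrt r$ colors are removed, and for square prime powers it fails once $\sqrt r\,(\log r)^{35}$ are removed. Besides the remaining cases of the conjecture, the threshold for prime $r$ is open. In $PG(2,r)$ with $r$ prime, a blocking set containing no line has at least $3(r+1)/2$ points [3], so the subplanes used here have no substitute of comparable size.
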